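# A DIVIDING LINE FOR UNIVERSAL GRAPHS

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** We ask when the triangle-free graphs that a formula defines in the models of a theory $T$ of cardinality $\lambda$ all embed in one triangle-free graph of cardinality $\lambda$. For $\lambda=\kappa^{+n}<2^\kappa$, $4\le n<\omega$, the exact dividing line is $\mathrm{SOP}_3$:

- If $T$ has $\mathrm{SOP}_3$ then, in ZFC, there is a formula for which no such graph exists.
- It is consistent that such graphs exist for all formulas of all theories of cardinality less than $\kappa$ without $\mathrm{SOP}_3$.

The second result rests on a structure theorem (Theorem 2.2): every model of a theory without $\mathrm{SOP}_3$ carries an algebra in which any two subalgebras are Kim-independent over their intersection. We also prove in ZFC that, already for $n\ge3$, a graph of cardinality $\lambda$ which contains all triangle-free graphs of that cardinality has arbitrarily large finite cliques.

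## §0 Introduction

If $\lambda=2^{<\lambda}>|T|$, a complete theory $T$ has a universal model in $\lambda$. When $\lambda<2^{<\lambda}$, two kinds of behaviour are known. For some classes a universal structure can be forced to exist. Shelah [S1] showed this for graphs, and Mekler [Me] for relational classes with enough amalgamation. For other classes cardinal arithmetic alone rules out a universal structure. Kojman and Shelah [KjS] proved this for linear orders, in regular $\lambda$ with $\kappa^+<\lambda<2^\kappa$. Kojman [K] found a class of graphs of the second kind, defined by countable forbidden subgraphs, and explained its behaviour by mapping embeddability onto set inclusion.

Shelah proposed finding the model-theoretic property that separates the two kinds ([S3], [S4, §5]). He showed that the theorem on linear orders extends to theories with $\mathrm{SOP}_4$ [S3] and to theories with the olive property [S5], some of which lack $\mathrm{SOP}_4$. In the other direction, small universal families in $\kappa^+$ have been forced for simple theories [S3] and for some others, triangle-free graphs among them ([S2], [DS]). These results do not locate a dividing line.

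We locate it for a graph-theoretic form of the problem. Throughout, $T$ is a complete theory with infinite models.

**0.1 Definition**: A formula $E(x,y)$, where $x,y$ are tuples of equal length, is *triangle-free* if in each $M\models T$ it defines a graph $E(M)$ without triangles. A *host* for $E$ in $\lambda$ is a triangle-free graph of cardinality $\lambda$ in which $E(M)$ embeds as an induced subgraph for every $M\models T$ of cardinality $\lambda$. We say that $T$ *has hosts in* $\lambda$ if every triangle-free formula has one.

If $M$ is universal then $E(M)$ is a host, so a theory with a universal model has hosts. For the edge relation of the generic triangle-free graph, a host is just a universal triangle-free graph.

**0.2 Theorem**: *Let $\kappa$ be infinite and $\lambda=\kappa^{+n}$, where $4\le n<\omega$.*

1. *If $|T|\le\lambda<2^\kappa$ and $T$ has $\mathrm{SOP}_3$, then $T$ does not have hosts in $\lambda$.*
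2. *Assume the GCH and let $\kappa$ be regular and uncountable. In some cardinal preserving extension $2^\kappa=\lambda^+$, and every theory of cardinality less than $\kappa$ without $\mathrm{SOP}_3$ has hosts in $\lambda$.*

For example, it is consistent that a countable theory has hosts in $\aleph_5$ if and only if it does not have $\mathrm{SOP}_3$. The main point is part (2), which shows that the hypothesis on $T$ in (1) cannot be weakened. It produces hosts, not universal models. Whether universal models can be obtained for all these theories is left open; see the end of Section 4.

Section 1 proves (1), by a representation of embeddability in the manner of [K]. Section 2 contains the structure theorem. In Section 3 we force a labelling of the points of all structures on $\lambda$, such that any two structures coincide where their labels do. Section 4 combines these two results to prove (2). Section 5, which uses no model theory, shows that allowing bounded cliques in the host does not help for the class of all triangle-free graphs.

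**NOTATION.** We write $G\le_w H$ if $G$ is isomorphic to a subgraph of $H$, not necessarily induced. The *complexity* $\operatorname{cp}T_\lambda$ is the least number of models of $T$ of cardinality $\lambda$ such that every model of that cardinality embeds elementarily in one of them. By $\operatorname{cf}[\lambda]^\mu$ we denote the cofinality of $([\lambda]^\mu,\subseteq)$. An *algebra* is a set with finitary operations, and a subset is *closed* if it is closed under them.

$T$ has $\mathrm{SOP}_3$ if for some formula $Q(z,z')$ there are tuples $d_i$, $i<\omega$, with $Q(d_i,d_j)$ for $i<j$, while $Q(z_0,z_1)\wedge Q(z_1,z_2)\wedge Q(z_2,z_0)$ is inconsistent.

We use three known results. The first is club guessing with few initial segments.

**0.3 Theorem** (Shelah; see [KjS, 3.7–3.9]): *Let $\theta,\nu$ be regular with $\theta^+<\nu$. There are a stationary $S\subseteq\nu$ and sequences $\langle c_\delta:\delta\in S\rangle$ and $\langle P_\beta:\beta<\nu\rangle$ such that:*

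- *$c_\delta$ is an unbounded subset of $\delta$ of order type $\theta$;*
- *$|P_\beta|<\nu$, and if $\alpha\in c_\delta$ has an immediate predecessor in $c_\delta$ then $c_\delta\cap\alpha\in\bigcup_{\beta<\alpha}P_\beta$;*
- *every club of $\nu$ includes some $c_\delta$.*

**0.4 Theorem** (Mutchnik [Mu], Chernikov [C]): *A theory without $\mathrm{SOP}_3$ is $\mathrm{NSOP}_1$.*

We need $\mathrm{NSOP}_1$ only through Kim-independence. Work in a monster model $\mathfrak C$. A formula $\varphi(x,b)$ *Kim-divides* over a model $M$ if $\{\varphi(x,b_k):k<\omega\}$ is inconsistent for some Morley sequence over $M$ in a global $M$-invariant extension of $\operatorname{tp}(b/M)$. Write $A\downarrow_M B$ if no formula in $\operatorname{tp}(A/MB)$ Kim-divides over $M$. This relation is monotone in $A$ and $B$ and has finite character. It holds whenever $\operatorname{tp}(A/MB)$ extends to a global $M$-invariant type, in particular when that type is finitely satisfiable in $M$.

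**0.5 Theorem** (Kaplan and Ramsey): *Let $T$ be $\mathrm{NSOP}_1$ and let $M\prec N$ be models.*

- (a) *Symmetry: $A\downarrow_M B$ iff $B\downarrow_M A$.*
- (b) *Transitivity: if $A\downarrow_M N$ and $A\downarrow_N B$ then $A\downarrow_M NB$.*
- (c) *The independence theorem: if $a\equiv_M a'$, $a\downarrow_M B$, $a'\downarrow_M C$ and $B\downarrow_M C$, then there is $a^*$ with $a^*\equiv_{MB}a$ and $a^*\equiv_{MC}a'$.*
- (d) *If $\langle b_k:k<\omega\rangle$ is $M$-indiscernible, $b_k\downarrow_M b_{<k}$ for all $k$, and $\varphi(x,b_0)$ does not Kim-divide over $M$, then $\{\varphi(x,b_k):k<\omega\}$ is consistent.*

Part (b) is the main theorem of [KR2]. The rest is from [KR1], where it is also shown that Kim-dividing and Kim-forking agree in these theories.

## §1 Set inclusion in triangle-free graphs

Fix an infinite $\kappa$ and apply 0.3 with $\theta=\kappa^{++}$ and $\nu=\kappa^{+4}$. Let $c_\delta(\xi)$ be the $\xi$-th element of $c_\delta$. For distinct $p,\delta\in S$ let $\Delta(p,\delta)$ be the least $\xi$ with $c_p(\xi)\ne c_\delta(\xi)$. Fix $\iota:\kappa^{++}\to\kappa$ which takes each value on unboundedly many successor ordinals.

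As in [KjS], we code subsets of $\kappa$ in linear orders along the sets $c_\delta$. The code must now be read in a triangle-free graph that contains the coding structure, and such a graph need not carry an order.

**1.1 Definition**: Let $X\subseteq\kappa$. Suppose $\xi=\Delta(p,\delta)$ and $c_p(\xi)<c_\delta(\xi)$. Put $p<_X\delta$ if $\iota(\xi)\in X$, and $\delta<_Xp$ otherwise. This is a lexicographic order, so it orders $S$ linearly. Let $\mathcal I_X$ consist of the non-empty convex sets
$$[\delta]_\gamma=\{p\in S: c_p(\xi)=c_\delta(\xi)\text{ for all }\xi<\gamma\},\qquad [\delta]^X_\gamma=\{p\in[\delta]_\gamma:p\le_X\delta\},$$
for $\delta\in S$ and $\gamma<\kappa^{++}$.

The graph $G_X$ has vertex set $S\cup(\mathcal I_X\times2)$. Join $p$ to $(I,0)$ and $(I,1)$ when $p\in I$, and join $(I,0)$ to $(J,1)$ when $I\cap J=\emptyset$. This graph is triangle-free and has cardinality $\kappa^{+4}$. For a graph $H$ let
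$$\Phi(H)=\{X\subseteq\kappa:G_X\le_wH\}.$$

The map $\Phi$ sends embeddability to inclusion. We shall bound the size of its values on triangle-free graphs.

Say that $p$ is an *$i$-branch of* $(\delta,\gamma)$ if $p\ne\delta$ and $\xi=\Delta(p,\delta)$ satisfies $\xi\ge\gamma$, $\iota(\xi)=i$ and $c_p(\xi)<c_\delta(\xi)$.

**1.2 Lemma**: *For every $b:S\to\kappa^{++}$ there are $\delta$, $\gamma$ and $\langle p_i:i<\kappa\rangle$ such that $p_i$ is an $i$-branch of $(\delta,\gamma)$ and $b(p_i)=\gamma$.*

*Proof*: The following holds for a club of $\alpha<\nu$. Whenever $t\in\bigcup_{\beta<\alpha}P_\beta$, $\gamma<\kappa^{++}$, and $t$ is an initial segment of $c_p$ for some $p$ with $b(p)=\gamma$, there is such a $p$ below $\alpha$. Choose $\delta$ with $c_\delta$ inside this club, and let $\gamma=b(\delta)$.

Given $i$, take a successor $\xi\ge\gamma$ with $\iota(\xi)=i$. Apply the property above to $\alpha=c_\delta(\xi)$ and $t=c_\delta\cap\alpha$, with $\delta$ as witness. We get $p_i<\alpha$ such that $b(p_i)=\gamma$ and $c_{p_i}$ begins with $t$. Then $c_{p_i}(\xi)<p_i<c_\delta(\xi)$. $\triangle$

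Let $H$ be triangle-free and let $f$ witness $G_X\le_wH$. For $I\in\mathcal I_X$ let $Z_f(I)$ be the set of common neighbours of $f(I,0)$ and $f(I,1)$. Then
$$f[I]\subseteq Z_f(I),\qquad\text{and}\qquad I\cap J=\emptyset\ \Rightarrow\ Z_f(I)\cap Z_f(J)=\emptyset.\tag{1}$$
The second statement holds because a vertex in the intersection would form a triangle with $f(I,0)$ and $f(J,1)$.

A vertex $q$ of $H$ is *separated* from $J\in\mathcal I_X$ if $q\in Z_f(I)$ for some $I\in\mathcal I_X$ disjoint from $J$. For $p\in S$ and $A\subseteq H$, call $(p,A)$ *$(f,\gamma)$-correct* if

- $f(p)\in A$, and
- every $q\in A$ which is separated from some $[p]_\xi$ is separated from $[p]_\gamma$.

Correctness persists when $\gamma$ increases. If $f(p)\in A$ and $|A|\le\kappa^+$, it holds for some $\gamma<\kappa^{++}$.

**1.3 Lemma**: *If $p$ is an $i$-branch of $(\delta,\gamma)$ and $(p,A)$ is $(f,\gamma)$-correct, then $i\in X$ iff $A\cap Z_f([\delta]^X_\gamma)\ne\emptyset$.*

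*Proof*: Let $I=[\delta]_\gamma^X$. If $i\in X$ then $p\in I$, so $f(p)\in A\cap Z_f(I)$.

Suppose $i\notin X$ and $q\in A\cap Z_f(I)$. For $\xi=\Delta(p,\delta)$, all of $[p]_{\xi+1}$ lies $<_X$-above $\delta$, and so misses $I$. Thus $q$ is separated from $[p]_{\xi+1}$. By correctness it is separated from $[p]_\gamma=[\delta]_\gamma$, which includes $I$. This contradicts (1). $\triangle$

**1.4 Theorem**: *Suppose $\kappa^{+4}\le\lambda=\operatorname{cf}[\lambda]^{\kappa^+}$. Then $|\Phi(H)|\le\lambda$ for every triangle-free graph $H$ of cardinality $\lambda$.*

The hypothesis holds for $\lambda=\kappa^{+n}$, $4\le n<\omega$. The proof uses the stabilization device from Shelah's proof of club guessing.

*Proof*: Fix a cofinal $\mathcal A\subseteq[H]^{\kappa^+}$ of size $\lambda$. Fix also a cofinal $\mathcal Y\subseteq[S\times\mathcal A]^{\le\kappa}$ of size $\lambda$. To obtain $\mathcal Y$, take a cofinal family of $\lambda$ sets of size $\kappa^+$, order each in type $\kappa^+$, and collect the proper initial segments.

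Suppose $|\Phi(H)|>\lambda$. By induction on $\zeta<\kappa^+$ we choose $X_\zeta\in\Phi(H)$ and an embedding $f_\zeta:G_{X_\zeta}\to H$. At stage $\zeta$, for $Y\in\mathcal Y$ and $\gamma<\kappa^{++}$, let
$$Y_{\zeta,\gamma}=\{(p,A)\in Y:(p,A)\text{ is }(f_\epsilon,\gamma)\text{-correct for all }\epsilon<\zeta\}.$$
For each choice of $Y$, $\gamma$, $\delta\in S$ and $u,v\in H$, form the set of all $i<\kappa$ such that
$$\text{for some }(p,A)\in Y_{\zeta,\gamma},\ p\text{ is an }i\text{-branch of }(\delta,\gamma)\text{ and }A\text{ contains a common neighbour of }u,v.\tag{2}$$
This gives at most $\lambda$ subsets of $\kappa$. Let $X_\zeta$ differ from all of them.

After the induction, choose for each $p\in S$ a set $A_p\in\mathcal A$ containing $f_\zeta(p)$ for all $\zeta<\kappa^+$. Then choose $b(p)<\kappa^{++}$ so that $(p,A_p)$ is $(f_\zeta,b(p))$-correct for all $\zeta$. Let $\delta,\gamma,p_i$ be as in 1.2, and let $Y\in\mathcal Y$ contain all the pairs $(p_i,A_{p_i})$.

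The sets $Y_{\zeta,\gamma}$ decrease with $\zeta$, and each of them contains all these pairs. Since $|Y|\le\kappa$, there is $\zeta$ with $Y_{\zeta,\gamma}=Y_{\zeta+1,\gamma}$. Every pair in $Y_{\zeta,\gamma}$ is then $(f_\zeta,\gamma)$-correct. Put $I=[\delta]^{X_\zeta}_\gamma$, $u=f_\zeta(I,0)$ and $v=f_\zeta(I,1)$. By 1.3, the set defined by (2) is $X_\zeta$. This contradicts the choice of $X_\zeta$. $\triangle$

**1.5 Claim**: *Let $T$ have $\mathrm{SOP}_3$. There is a triangle-free formula $E$ such that, for $\lambda\ge|T|+\kappa^{+4}$, every $W\subseteq\mathcal P(\kappa)$ of size at most $\lambda$ is included in $\Phi(E(M))$ for some $M\models T$ of cardinality $\lambda$.*

*Proof*: Let $Q$ witness $\mathrm{SOP}_3$. A vertex consists of two tuples $z_0,z_1$ and three further elements. Its *sort* $k\in\{0,1,2\}$ is the number of distinct elements among these three, minus one. We write it as $(z_0,z_1;k)$. The edges are as follows.

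- $(y,y';2)$ is joined to $(z_0,z_1;k)$, for $k<2$, iff $Q(z_0,y)\wedge Q(y,z_1)$.
- $(z_0,z_1;0)$ is joined to $(z'_0,z'_1;1)$ iff $Q(z_1,z'_0)\vee Q(z'_1,z_0)$.

A triangle would have one vertex of each sort, and would give a $Q$-cycle $y,z_1,z_0'$ or $y,z_1',z_0$. So $E$ is triangle-free.

Given $X$, extend $(S,<_X)$ by two new points $l_I,r_I$ for each $I\in\mathcal I_X$, placed in the cuts at the lower and upper ends of $I$. Within each cut put all points $r_I$ before all points $l_J$. Then $r_I<l_J$ whenever $I$ lies entirely below $J$.

By compactness, some $M$ of cardinality $\lambda$ contains, for each $X\in W$, a $Q$-chain $\langle d_t\rangle$ indexed by this order. The $d_t$ are distinct, since $Q$ is irreflexive. The map $p\mapsto(d_p,d_p;2)$, $(I,k)\mapsto(d_{l_I},d_{r_I};k)$ shows that $G_X\le_wE(M)$. $\triangle$

*Proof of Theorem 0.2(1)*: By 1.5 a host $H$ for $E$ would have $\Phi(H)=\mathcal P(\kappa)$. By 1.4, $|\Phi(H)|\le\lambda<2^\kappa$. $\triangle$

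The representation often determines the complexity exactly.

**1.6 Corollary**: *Let $T$ have $\mathrm{SOP}_3$, let $\lambda$ be as in 1.4, and suppose $|T|<\lambda<2^\kappa$. Then*
$$\operatorname{cf}[2^\kappa]^\lambda\le\operatorname{cp}T_\lambda\le\operatorname{cf}[2^{<\lambda}]^\lambda.$$

*Proof*: By 1.4 and 1.5, the map $M\mapsto\Phi(E(M))$ sends a universal family to a cofinal subset of $[\mathcal P(\kappa)]^{\le\lambda}$. This gives the first inequality.

For the second, consider complete types in variables $\langle x_\beta:\beta<\alpha\rangle$, for $\alpha<\lambda$. There are $2^{<\lambda}$ of them. Let $W$ be a set of $\lambda$ such types, closed under restriction to initial segments. Take a constant $e_r$ for each $r\in W$ of successor length. Require each $r\in W$ of length $\alpha$ to be realized by $\langle e_{r\restriction(\beta+1)}:\beta<\alpha\rangle$.

These requirements are consistent. Indeed, finitely many constants can be interpreted in order of length, each being constrained only by its type over its predecessors. A model of the requirements of cardinality $\lambda$ embeds every model on $\lambda$ whose initial segments have their types in $W$. Now let $W$ range over the closures of the members of a cofinal family. $\triangle$

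## §2 Independent submodels

In this section $T$ is $\mathrm{NSOP}_1$. Local character for Kim-independence [KRS] says that a tuple is independent from a model over a club of submodels. We need a statement about all pairs of submodels at once. Its model is the weak Freese–Nation property of partial orders [FKS].

Kim-independence does not in general survive an enlargement of the base. The following case will suffice.

**2.1 Lemma**: *Let $C'\prec C$ be models and $b\downarrow_{C'}C$. If $\varphi(x,b)$ does not Kim-divide over $C'$, then it does not Kim-divide over $C$.*

*Proof*: Let $\langle b_k\rangle$ be a Morley sequence over $C$ in a global $C$-invariant extension of $\operatorname{tp}(b/C)$. Then $b_k\downarrow_{C'}C$ and $b_k\downarrow_Cb_{<k}$. By transitivity $b_k\downarrow_{C'}b_{<k}$. By 0.5(d), applied over $C'$, the set $\{\varphi(x,b_k):k<\omega\}$ is consistent. $\triangle$

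**2.2 Theorem**: *Every $M\models T$ carries an algebra with $|T|$ operations such that for any non-empty closed sets $A,B$, the sets $A$, $B$ and $A\cap B$ are elementary submodels of $M$, and*
$$A\downarrow_{A\cap B}B.$$

*Proof*: Take a large regular $\chi$ and a well ordering $<_\chi$ of $H(\chi)$. Let $H,K\prec(H(\chi),\in,<_\chi)$ both contain $T$ and all ordinals $\le|T|$. Because of the well ordering, $H\cap K$ is also an elementary submodel. We prove that for every model $M\in H\cap K$ of $T$,
$$H\cap M\ \downarrow_{H\cap K\cap M}\ K\cap M.\tag{3}$$
The theorem follows from (3). As operations take the restrictions to $M$ of the functions definable in $(H(\chi),\in,<_\chi)$ from $M$, $T$ and ordinals $\le|T|$, replacing any value outside $M$ by the first argument. Every non-empty closed set is then of the form $H\cap M$.

We prove (3) by induction on $\mu=|M|$. If $\mu\le|T|$ then $M\subseteq H\cap K$, and (3) is trivial. Otherwise let $\langle M_\alpha:\alpha\le\mu\rangle\in H\cap K$ be a continuous elementary chain with $M_\mu=M$ and $|M_\alpha|<\mu$ for $\alpha<\mu$. Put
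$$A=H\cap M,\qquad B=K\cap M,\qquad C=A\cap B,$$
and let $A_\alpha,B_\alpha,C_\alpha$ be their intersections with $M_\alpha$.

Let $\alpha\in H\cap\mu$. By elementarity, a formula over $A$ which has a solution in $M_\alpha$ has one in $A_\alpha$. The same applies to $K$ and to $H\cap K$. Hence
$$M_\alpha\downarrow_{A_\alpha}A\quad(\alpha\in H),\qquad M_\alpha\downarrow_{B_\alpha}B\quad(\alpha\in K),\qquad M_\alpha\downarrow_{C_\alpha}C\quad(\alpha\in H\cap K),\tag{4}$$
and in each case the base is an elementary submodel of $M$.

Let $\delta=\sup(H\cap K\cap\mu)$. This is a limit ordinal, and $C\subseteq M_\delta$. We show by induction on $\gamma\in[\delta,\mu]$ that $A_\gamma\downarrow_CB_\gamma$.

*Case 1: $\gamma=\delta$.* Suppose $\varphi(a,b)$ holds, with $a$ from $A_\delta$ and $b$ from $B_\delta$. Choose $\alpha\in H\cap K\cap\mu$ with $a,b$ in $M_\alpha$. By (3) for the smaller model $M_\alpha$, the formula $\varphi(x,b)$ does not Kim-divide over $C_\alpha$. By (4), $b\downarrow_{C_\alpha}C$. So by 2.1 the formula does not Kim-divide over $C$. Since $C\subseteq B_\delta$, this covers all formulas of $\operatorname{tp}(A_\delta/CB_\delta)$.

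*Case 2: $\gamma>\delta$ is a limit.* Use finite character.

*Case 3: $\gamma=\alpha+1$ with $\alpha\ge\delta$.* Then $\alpha\notin H\cap K$, and by symmetry we may assume $\alpha\notin K$. The ordinal $\alpha$ is definable from the chain and any element of $M_{\alpha+1}\setminus M_\alpha$, so $B_\gamma=B_\alpha$. If $\alpha\notin H$ then also $A_\gamma=A_\alpha$, and we are done.

If $\alpha\in H$, then $B_\alpha\downarrow_{A_\alpha}A_\gamma$ by (4). Also $B_\alpha\downarrow_CA_\alpha$, by the induction hypothesis and symmetry. Transitivity gives $B_\alpha\downarrow_CA_\gamma$, and symmetry finishes the case.

For $\gamma=\mu$ we obtain (3). $\triangle$

## §3 Labelling all structures

**3.1 Definition**: $\mathrm U(\lambda,\theta)$ says that to every $c:[\lambda]^2\to\theta$ one can assign a *labelling* $t_c:\lambda\to\lambda$ so that $c(\alpha,\beta)=d(\alpha,\beta)$ whenever $t_c$ and $t_d$ agree at both $\alpha$ and $\beta$.

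$\mathrm{AD}(\lambda,\theta)$ says that there are $\lambda^+$ functions from $\lambda$ to $\lambda$, any two of which agree at fewer than $\theta$ points.

The first statement is a form of the existence of a universal function in the sense of Sierpiński; see [LMSW]. Labels may be taken from any fixed set of size $\lambda$.

We need $\mathrm U(\lambda,\lambda)$, and we obtain it by descending through the cardinals one at a time. This follows Baumgartner's method for thinning out almost disjoint families [B]. The use of such a family to keep embeddings apart comes from [S1]. A forcing is *$\theta$-closed* if decreasing sequences of length less than $\theta$ have lower bounds.

**3.2 Lemma**: *Suppose $\aleph_0<\theta=\theta^{<\theta}<\lambda=\operatorname{cf}\lambda=\lambda^\theta$, $2^\lambda=\lambda^+$, and both $\mathrm U(\lambda,\lambda)$ and $\mathrm{AD}(\lambda,\theta^+)$ hold. Then some $\theta$-closed, $\theta^+$-c.c. forcing forces $2^\theta=2^\lambda=\lambda^+$, $\mathrm U(\lambda,\lambda)$ and $\mathrm{AD}(\lambda,\theta)$.*

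*Proof*: Let $\langle g_i:i<\lambda^+\rangle$ witness $\mathrm{AD}(\lambda,\theta^+)$. For $i\ne j$ let $e_{ij}=\{\alpha:g_i(\alpha)=g_j(\alpha)\}$. This set has size at most $\theta$, so it is bounded in $\lambda$.

A *rectangle* $p$ consists of sets $w^p\in[\lambda^+]^{<\theta}$ and $s^p\in[\lambda]^{<\theta}$, and entries $p(i,\alpha)<\theta$ for $(i,\alpha)\in w^p\times s^p$. For distinct $i,j\in w^p$ put
$$D^p_{ij}=\{\alpha\in s^p\cap e_{ij}:p(i,\alpha)=p(j,\alpha)\}.$$
Write $q\le p$ if $w^q\supseteq w^p$, $s^q\supseteq s^p$, the entries of $p$ are entries of $q$, and $D^q_{ij}=D^p_{ij}$ for all distinct $i,j\in w^p$.

Let $p|\beta$ be the restriction of $p$ with sets $w^p$ and $s^p\cap\beta$. Then $q\le p$ implies $q|\beta\le p|\beta$. If $p$ and $q$ agree on their common part, let $p*q$ be a rectangle on $(w^p\cup w^q)\times(s^p\cup s^q)$ which contains both, and whose remaining entries are *fresh*: pairwise distinct and not used in $p$ or $q$.

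There are $\lambda^+$ rectangles. Consider all functions $\tau$ that assign to each pair $\alpha<\beta<\lambda$ a map $\tau(\alpha,\beta)$ from a set of at most $\theta$ rectangles into $\theta$. Since $2^\lambda=\lambda^+$, we can list them as $\langle\tau_i:i<\lambda^+\rangle$. They will serve as names for colourings.

**The forcing.** We define sets of rectangles $\mathbb P_\gamma$, ordered by $\le$, by recursion on $\gamma\le\lambda$. Suppose $\mathbb P_\beta$ is defined and $\alpha<\beta$.

- If the domain of $\tau_i(\alpha,\beta)$ is a maximal antichain of $\mathbb P_\beta$, then $p$ *gives* $(i,\alpha,\beta)$ *the value* $\xi$ when $p|\beta\le r$ for some $r$ with $\tau_i(\alpha,\beta)(r)=\xi$.
- Otherwise every rectangle gives $(i,\alpha,\beta)$ the value $0$.

Let $\mathbb P_\gamma$ consist of the rectangles $p$ with $s^p\subseteq\gamma$ such that
$$\text{if }\alpha<\beta\text{ lie in }D^p_{ij},\text{ then }p\text{ gives }(i,\alpha,\beta)\text{ and }(j,\alpha,\beta)\text{ a common value.}\tag{5}$$
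Put $\mathbb P=\mathbb P_\lambda$. If $p\in\mathbb P$ then $p|\beta\in\mathbb P_\beta$, so a condition gives each triple at most one value. Values persist under $\le$.

The union of a decreasing sequence of fewer than $\theta$ conditions is a lower bound, so $\mathbb P$ is $\theta$-closed. Any index can be added to $w^p$, and any ordinal to $s^p$, by using fresh entries.

**Giving values.** Suppose $p\in\mathbb P$, $q\in\mathbb P_\beta$ and $q\le p|\beta$. Let $r=p*q$. Then $r|\beta=q$. We have $D^r_{ij}=D^p_{ij}$ for $i,j\in w^p$, and $D^r_{ij}=D^q_{ij}$ for all other pairs. Hence $r\le p$, and $r$ satisfies (5).

It follows that any condition can be extended to give a value to any one triple. Call $p$ *complete* if it gives a value to every $(i,\alpha,\beta)$ with $i\in w^p$ and $\alpha<\beta$ in $s^p$. Since $\mathbb P$ is $\theta$-closed and $\theta$ is regular and uncountable, the complete conditions are dense.

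**The chain condition.** Take $\theta^+$ complete conditions. For each of them let
$$v^p=w^p\cup s^p\cup\{g_i(\alpha):i\in w^p,\ \alpha\in s^p\}.$$
Since $\theta^{<\theta}=\theta$, we may assume that the sets $v^p$ form a $\Delta$-system. We may also assume that for any two of the conditions there is a bijection $\pi:v^p\to v^q$ which fixes the root pointwise and preserves the sets $w$ and $s$, the function $(i,\alpha)\mapsto g_i(\alpha)$, the entries, and the values given to triples.

Let $w_0$ and $s_0$ be the common parts of the sets $w^p$ and $s^p$. The union of the $e_{ij}$, for distinct $i,j\in w_0$, has size at most $\theta$. Choose two conditions $p,q$ for which $s^p\setminus s_0$ and $s^q\setminus s_0$ miss this union. Let $r=p*q$.

Suppose $i,j\in w^p$ are distinct and $\alpha\in s^q\setminus s_0$. Either $i,j\in w_0$ and $\alpha\notin e_{ij}$, or one of $r(i,\alpha),r(j,\alpha)$ is fresh. So $r\le p$, and likewise $r\le q$.

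It remains to check (5) for $i\in w^p\setminus w_0$ and $j\in w^q\setminus w_0$. By freshness $D^r_{ij}\subseteq s_0$. Let $j'=\pi^{-1}(j)$. For $\alpha\in D^r_{ij}$, the ordinal $g_i(\alpha)=g_j(\alpha)$ lies in the root, so it equals $g_{j'}(\alpha)$. Also $p(i,\alpha)=q(j,\alpha)=p(j',\alpha)$. Thus $j'=i$ or $D^r_{ij}\subseteq D^p_{ij'}$.

In either case, for $\alpha<\beta$ in $D^r_{ij}$, the condition $p$ gives $(i,\alpha,\beta)$ and $(j',\alpha,\beta)$ the same value. This is the value that $q$ gives $(j,\alpha,\beta)$. So $r\in\mathbb P$.

**The extension.** Let $G$ be generic. Let $h_i(\alpha)=(g_i(\alpha),p(i,\alpha))$, for any $p\in G$ in which the entry is defined. If $p\in G$ and $i,j\in w^p$ are distinct, then $h_i$ and $h_j$ agree exactly on $D^p_{ij}$. This proves $\mathrm{AD}(\lambda,\theta)$.

By density, the second coordinates of the $h_i\restriction\theta$ are pairwise distinct, so $2^\theta\ge\lambda^+$. Counting names gives $2^\lambda=\lambda^+$.

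Next we prove $\mathrm U(\lambda,\theta)$. Let $c:[\lambda]^2\to\theta$ in $V[G]$ have the name $\dot c$. In $V$ choose maximal antichains $A_{\alpha\beta}$ deciding $\dot c(\alpha,\beta)$. Choose in $V$ an increasing $\rho:\lambda\to\lambda$ such that, whenever $\alpha<\beta$ and $r\in A_{\alpha\beta}$, the set $s^r$ and all $e_{ij}$ for distinct $i,j\in w^r$ are included in $\rho(\beta)$. For such $r$ and any $p$,
$$p\le r\iff p|\rho(\beta)\le r.$$
So $A_{\alpha\beta}$ is a maximal antichain of $\mathbb P_{\rho(\beta)}$.

Choose $i$ such that, for all $\alpha<\beta$, the map $\tau_i(\rho(\alpha),\rho(\beta))$ has domain $A_{\alpha\beta}$ and records the decisions. If a member of $G$ gives $(i,\rho(\alpha),\rho(\beta))$ a value, that value is $c(\alpha,\beta)$. Put
$$t_c(\alpha)=\big(\rho(\alpha),\,h_i(\rho(\alpha))\big).$$
Suppose $t_c$ and $t_d$ agree at $\alpha<\beta$, and let $j$ be the index chosen for $d$. If $i=j$, then $c(\alpha,\beta)$ and $d(\alpha,\beta)$ are the value of the same triple. If $i\ne j$, then $\rho(\alpha),\rho(\beta)\in D^p_{ij}$ for some $p\in G$, and (5) gives $c(\alpha,\beta)=d(\alpha,\beta)$.

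Finally let $c:[\lambda]^2\to\lambda$ in $V[G]$. By the chain condition there are $c_0:[\lambda]^2\to({}^\theta\lambda)^V$ in $V$ and $c_1:[\lambda]^2\to\theta$ in $V[G]$ with
$$c(\alpha,\beta)=c_0(\alpha,\beta)\big(c_1(\alpha,\beta)\big).$$
Since $\lambda^\theta=\lambda$ in $V$, a fixed witness to $\mathrm U(\lambda,\lambda)$ in $V$ supplies a labelling $t_{c_0}$. The labellings $t_c=(t_{c_0},t_{c_1})$ witness $\mathrm U(\lambda,\lambda)$ in $V[G]$. $\triangle$

**3.3 Theorem**: *Let $\aleph_0<\kappa=\kappa^{<\kappa}$ and $\lambda=\kappa^{+n}$ with $1\le n<\omega$. Suppose $2^\theta=\theta^+$ for $\kappa\le\theta\le\lambda$. Then some cardinal preserving extension satisfies $\lambda^{<\kappa}=\lambda$, $2^\kappa=\lambda^+$ and $\mathrm U(\lambda,\lambda)$.*

*Proof*: In the ground model $\lambda^{<\lambda}=\lambda$. So the labellings $t_c(\beta)=\langle c(\alpha,\beta):\alpha<\beta\rangle$ witness $\mathrm U(\lambda,\lambda)$. The functions $\alpha\mapsto X\cap\alpha$, for $X\subseteq\lambda$, witness $\mathrm{AD}(\lambda,\lambda)$.

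Apply 3.2 successively with $\theta=\kappa^{+(n-1)},\dots,\kappa^+,\kappa$. The steps before step $\theta$ add no sequences of ordinals of length $\theta$. Hence $\theta^{<\theta}=\theta$ and $\lambda^\theta=\lambda$ still hold when that step is reached. No step adds sequences of length less than $\kappa$. $\triangle$

We now pass from colourings of pairs to structures. Constants are treated as constant unary operations.

**3.4 Lemma**: *Assume $\mathrm U(\lambda,\lambda)$ and $\lambda^\sigma=\lambda$, with $\sigma$ infinite. Fix a vocabulary of size at most $\sigma$. To every structure $M$ with universe $\lambda$ one can assign $t_M:\lambda\to\lambda$ so that for any two structures the set*
$$D(M,N)=\{\alpha:t_M(\alpha)=t_N(\alpha)\}$$
*is closed under the operations of both, and $M$ and $N$ coincide on it.*

*Proof*: First we assign labellings to all $c:\lambda^k\to\lambda$ so that $c(\bar a)=d(\bar a)$ whenever $t_c$ and $t_d$ agree on the entries of $\bar a$. For $k=1$ take $t_c=c$. For $k=2$ apply $\mathrm U(\lambda,\lambda)$ to the colouring $(c(\alpha,\beta),c(\beta,\alpha))$, $\alpha<\beta$, and add $c(\alpha,\alpha)$ to the label of $\alpha$.

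For the step from $k$ to $k+1$ fix a bijection $e:\lambda^k\to\lambda$. Define $c'(e(\bar a),b)=c(\bar a,b)$ and $c''=t_{c'}\circ e$, and let $t_c=(t_{c'},t_{c''})$. If $t_c$ and $t_d$ agree on $\bar a$ and $b$, then $c''(\bar a)=d''(\bar a)$. So $t_{c'}$ and $t_{d'}$ agree at $e(\bar a)$ and at $b$, whence $c(\bar a,b)=d(\bar a,b)$.

Now let $t^0_M(\alpha)$ code the labels of $\alpha$ for all operations of $M$ and for the characteristic functions of all its relations. Let $t_M^{m+1}(\alpha)$ code the labels of $\alpha$ for all the functions $t^m_M\circ F^M$, where $F$ is an operation symbol. Let $t_M(\alpha)$ code $\langle t^m_M(\alpha):m<\omega\rangle$. Fixed codings into $\lambda$ exist because $\lambda^\sigma=\lambda$.

Suppose $\bar a$ is from $D(M,N)$. Agreement of $t^0_M$ and $t^0_N$ shows that the relations and operations of $M$ and $N$ agree at $\bar a$. Let $b=F^M(\bar a)=F^N(\bar a)$. Agreement of $t^{m+1}_M$ and $t_N^{m+1}$ on $\bar a$ gives $t^m_M(b)=t_N^m(b)$, for each $m$. So $b\in D(M,N)$. $\triangle$

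## §4 The dividing line

**4.1 Theorem**: *Assume $\mathrm U(\lambda,\lambda)$ and $\lambda^{|T|}=\lambda$, and let $T$ be a theory without $\mathrm{SOP}_3$. There are a set $V$ of cardinality $\lambda$ and injections $f_M:M\to V$, one for each model $M$ of $T$ with universe $\lambda$, with the following property. For any three such models $M_1,M_2,M_3$ there is a map $g$ from the union of their images into $\mathfrak C$ such that each $g\circ f_{M_i}$ is elementary. Consequently $T$ has hosts in $\lambda$.*

*Proof*: By 0.4, $T$ is $\mathrm{NSOP}_1$. Expand each model $M$ on $\lambda$ by the operations of Theorem 2.2 and by the constant operation with value $0$. Use one vocabulary of size $|T|$ for all these expansions. Apply 3.4 to them, and put
$$V=\lambda\times\lambda,\qquad f_M(\alpha)=(\alpha,t_M(\alpha)).$$

Given $M_1,M_2,M_3$, write $D_{ij}=D(M_i,M_j)$. We need elementary embeddings $e_i:M_i\to\mathfrak C$ such that $e_i$ and $e_j$ agree on $D_{ij}$. A non-empty $D_{ij}$ contains $0$ and is a common elementary submodel of $M_i$ and $M_j$. If at most one $D_{ij}$ is non-empty, ordinary amalgamation suffices.

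Otherwise the three labellings agree at $0$. Let $R$ be the set of all points where the three agree. Then $R$ is a common elementary submodel of the three models, and it is the intersection of *any two* of $D_{12},D_{13},D_{23}$. So Theorem 2.2 gives three independence statements over the same base:
$$D_{12}\downarrow_RD_{13}\ \text{ in }M_1,\qquad D_{12}\downarrow_RD_{23}\ \text{ in }M_2,\qquad D_{13}\downarrow_RD_{23}\ \text{ in }M_3.$$

Choose $e_3$ arbitrarily. Then choose $e_1$ agreeing with $e_3$ on $D_{13}$, and $e_2$ agreeing with $e_3$ on $D_{23}$. Identify $R$ with its image, and let $a$ enumerate $D_{12}$. Since $D_{12}$ is elementary in both $M_1$ and $M_2$, we have $e_1(a)\equiv_Re_2(a)$.

By the independence theorem there is $a^*$ which has the type of $e_1(a)$ over $e_3[D_{13}]$ and the type of $e_2(a)$ over $e_3[D_{23}]$. Compose $e_1$ with an automorphism that fixes $e_3[D_{13}]$ pointwise and sends $e_1(a)$ to $a^*$. Do the same for $e_2$ over $e_3[D_{23}]$. The resulting embeddings are as required.

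Now let $E$ be a triangle-free formula on $k$-tuples. Let $H$ be the graph on $V^k$ whose edges are the images of the edges of all the graphs $E(M)$. A triangle in $H$ would have its edges in the images of three models, and $g$ would carry it to a triangle in $E(\mathfrak C)$. So $H$ is triangle-free.

If $f_M(a)$ and $f_M(b)$ are joined in $H$ by an edge coming from $N$, the map $g$ for $M,N,N$ shows that $M\models E(a,b)$. So $f_M$ embeds $E(M)$ as an induced subgraph. $\triangle$

*Proof of Theorem 0.2(2)*: Pass to the extension given by 3.3. There $\lambda^{|T|}=\lambda$ whenever $|T|<\kappa$, so 4.1 applies. $\triangle$

**4.2 Corollary**: *The following are equivalent for a complete theory $T$.*

1. *$T$ does not have $\mathrm{SOP}_3$.*
2. *In some forcing extension there is $\kappa$ with $|T|\le\kappa^{+4}<2^\kappa$ such that $T$ has hosts in $\kappa^{+4}$.*

*Proof*: Whether $T$ has $\mathrm{SOP}_3$ depends only on which sentences belong to $T$, so it is absolute. Hence (2) implies (1) by 0.2(1). Conversely, take a regular $\kappa>|T|$. The hypotheses of 3.3 for $n=4$ can be arranged by finitely many collapses. Then apply 3.3 and 4.1. $\triangle$

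**Discussion.** With two models in place of three, the amalgamation statement in 4.1 holds for every theory, using Skolem functions in place of 2.2. With three models it characterizes the absence of $\mathrm{SOP}_3$, in the extension of Theorem 0.2(2). With all finite numbers of models it would give a universal model, by compactness.

The argument above does not give this last version. Among four or more models the sets of agreement need not meet in a single base, and the independence theorem no longer applies directly. It is not decided here whether every theory without $\mathrm{SOP}_3$ consistently has a universal model in some $\kappa^{+4}<2^\kappa$.

## §5 Cliques in a graph that contains all triangle-free graphs

For theories without $\mathrm{SOP}_3$ a host can be kept free of triangles. For the class of all triangle-free graphs, no finite bound on cliques can be kept.

**5.1 Theorem**: *Let $\kappa$ be infinite and $\lambda=\kappa^{+n}<2^\kappa$, where $3\le n<\omega$. Suppose $H$ has cardinality $\lambda$ and $G\le_wH$ for every triangle-free $G$ of cardinality $\lambda$. Then $H$ contains $K_m$ for every finite $m$.*

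In this section algebras have at most $\kappa^+$ operations. There is a family $\mathcal S\subseteq[\lambda]^{\kappa^+}$ of size $\lambda$ such that, in every algebra on $\lambda$, every point lies in a closed member of $\mathcal S$. This follows by induction along the cardinals from $\kappa^+$ to $\lambda$, since every algebra on a regular cardinal above $\kappa^+$ has unboundedly many closed proper initial segments.

A *guess* is a pair $(\beta,\langle A_i:i<\kappa\rangle)$, with $\beta<\lambda$ and $A_i\in\mathcal S$, such that the sets $A_i\setminus\beta$ are non-empty and pairwise disjoint. It *succeeds* for an algebra if all the $A_i$ are closed.

**5.2 Lemma**: *There is a set of at most $\lambda$ guesses which contains a successful guess for every algebra on $\lambda$.*

*Proof*: Every algebra has some successful guess. To see this, choose for each $\alpha<\lambda$ of cofinality $\kappa^{++}$ a closed $A_\alpha\in\mathcal S$ with $\alpha\in A_\alpha$. By Fodor's lemma there is $\beta$ such that $A_\alpha\cap\alpha\subseteq\beta$ for unboundedly many $\alpha$. Pick $\kappa$ such ordinals above $\beta$, each above the sets belonging to those picked earlier.

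Suppose the lemma fails. Fix a cofinal $\mathcal Y\subseteq[\mathcal S]^\kappa$ of size $\lambda$. We choose algebras $\mathfrak A_\zeta$ for $\zeta<\kappa^+$. At stage $\zeta$, for $Y\in\mathcal Y$, let $Y_\zeta$ be the set of members of $Y$ that are closed in all earlier algebras. For each $Y$ and $\beta$ select, if possible, a guess with first coordinate $\beta$ and with all its sets in $Y_\zeta$. Let $\mathfrak A_\zeta$ be an algebra for which no selected guess succeeds.

Take a guess $(\beta,\langle A_i\rangle)$ that succeeds for all the $\mathfrak A_\zeta$ together, and $Y\in\mathcal Y$ containing all the $A_i$. A guess was then selected for $Y$ and $\beta$ at every stage. For some $\zeta$ we have $Y_\zeta=Y_{\zeta+1}$. The guess selected at that stage succeeds for $\mathfrak A_\zeta$, a contradiction. $\triangle$

*Proof of Theorem 5.1*: Assume $H$ has vertex set $\lambda$, and fix $m\ge2$. Index the guesses of 5.2 as $(\beta^s,\langle A^s_i\rangle)$, for $s$ in a set $B\subseteq\lambda$, in such a way that $A^s=\bigcup_iA_i^s$ is included in $s$.

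For $X:\kappa\to m$ define a graph $G^X$ on $B\times m$. Join $(r,k)$ to $(s,l)$, where $k<l$, if for some $i$ with $X(i)=k$,
$$r\in A_i^s\setminus\beta^s\quad\text{and}\quad A^r\subseteq A^s_i.$$
Suppose $(q,j),(r,k),(s,l)$ were a triangle, with $j<k<l$. Then $q\in A_i^s\setminus\beta^s$ with $X(i)=j$, and $q\in A^r\subseteq A^s_{i'}$ with $X(i')=k$. This contradicts disjointness. So $G^X$ is triangle-free, and there is an embedding $f_X:G^X\to H$.

Choose an algebra $\mathfrak A_X$ on $\lambda$ whose closed sets $A$ satisfy:

- (i) if $r\in A\cap B$, then $A^r\subseteq A$ and $f_X(r,k)\in A$ for all $k<m$;
- (ii) if $F\subseteq A$ is finite, $\alpha\in A$, $k<m$, and $f_X(r,k)$ is adjacent to all of $F$ for some $r\in B\setminus\alpha$, then there is such an $r$ in $A$.

Let $s_X$ index a successful guess for $\mathfrak A_X$.

By [EK] there is a family of $2^\kappa$ functions from $\kappa$ to $m$ such that any finitely many distinct members take any prescribed values at some common point. Since $\lambda<2^\kappa$, there are distinct $X_0,\dots,X_{m-1}$ in this family with the same $s=s_{X_k}$ and the same vertices $x_l=f_{X_k}(s,l)$, $l<m$. Choose $i$ with $X_k(i)=k$ for all $k$. The set $A=A_i^s$ is closed in every $\mathfrak A_{X_k}$. Fix $\alpha\in A\setminus\beta^s$.

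By induction on $k<m$ we find $y_k\in A$ adjacent to $y_j$ for $j<k$ and to $x_l$ for $l>k$. At stage $k$, the vertex $x_k=f_{X_k}(s,k)$ is adjacent to $y_0,\dots,y_{k-1}$, and $s>\alpha$. By (ii) there is $r\in(A\cap B)\setminus\alpha$ such that $y_k=f_{X_k}(r,k)$ is adjacent to them too. By (i), $y_k\in A$ and $A^r\subseteq A$. Since $X_k(i)=k$, the vertex $(r,k)$ is joined in $G^{X_k}$ to $(s,l)$ for all $l>k$. So $y_k$ is as required.

The vertices $y_0,\dots,y_{m-1}$ form a clique. $\triangle$

**5.3 Corollary**: *For $\lambda$ as in 5.1 and finite $m$, no class of $K_m$-free graphs that contains all triangle-free graphs has a universal member in $\lambda$, even for embeddings that need not be induced.* $\triangle$

## References

[B] J. E. Baumgartner, *Almost-disjoint sets, the dense set problem and the partition calculus*, Ann. Math. Logic 9 (1976).

[C] A. Chernikov, *SOP₂ = SOP₃*, arXiv:2608.13291.

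[DS] M. Džamonja and S. Shelah, *On the existence of universal models*, Arch. Math. Logic 43 (2004).

[EK] R. Engelking and M. Karłowicz, *Some theorems of set theory and their topological consequences*, Fund. Math. 57 (1965).

[FKS] S. Fuchino, S. Koppelberg and S. Shelah, *Partial orderings with the weak Freese–Nation property*, Ann. Pure Appl. Logic 80 (1996).

[K] M. Kojman, *Representing embeddability as set inclusion*, preprint (1995); J. London Math. Soc. 58 (1998).

[KjS] M. Kojman and S. Shelah, *Nonexistence of universal orders in many cardinals*, J. Symbolic Logic 57 (1992); arXiv:math/9209201.

[KR1] I. Kaplan and N. Ramsey, *On Kim-independence*, J. Eur. Math. Soc. 22 (2020).

[KR2] I. Kaplan and N. Ramsey, *Transitivity of Kim-independence*, Adv. Math. 379 (2021).

[KRS] I. Kaplan, N. Ramsey and S. Shelah, *Local character of Kim-independence*, Proc. Amer. Math. Soc. 147 (2019).

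[LMSW] P. B. Larson, A. W. Miller, J. Steprāns and W. A. R. Weiss, *Universal functions*, Fund. Math. 227 (2014).

[Me] A. H. Mekler, *Universal structures in power ℵ₁*, J. Symbolic Logic 55 (1990).

[Mu] S. Mutchnik, *On NSOP₂ theories*, arXiv:2206.08512.

[S1] S. Shelah, *Universal graphs without instances of CH: revisited*, Israel J. Math. 70 (1990).

[S2] S. Shelah, *The universality spectrum: consistency for more classes*, arXiv:math/9412229.

[S3] S. Shelah, *Toward classifying unstable theories*, Ann. Pure Appl. Logic 80 (1996).

[S4] S. Shelah, *On what I do not understand (and have something to say), model theory*, arXiv:math/9910158.

[S5] S. Shelah, *No universal group in a cardinal*, arXiv:1311.4997.
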